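\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{propp}[theo]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\D{\mathcal D}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\rem{\medskip\noindent{\bf Remark:} }

\title{\bf Sharp blow-up profile and optimal regularity of the blow-up curve for the complex-valued semilinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the non-characteristic blow-up points of the complex-valued equation $\partial_t^2u=\partial_x^2u+|u|^{p-1}u$, for any $p>1$ and arbitrary data of locally finite energy. We first determine exactly which blow-up curves and phases occur locally: they are the spacelike curves of class $H^{2p/(p-1)}$ and the phases of class $H^{(p+1)/(p-1)}$. Then, we find the optimal speed of convergence to the blow-up profile in self-similar variables. It is $e^{-s}$ for $p<5$, $\sqrt s\,e^{-s}$ for $p=5$, and $e^{-\frac{p+3}{2(p-1)}s}$ for $p>5$. When $p<5$, we also compute the next term of the profile. In this class of solutions, only H\"older regularity of the slope and of the phase, and exponential convergence, were known, with an unspecified exponent, even in the real case.
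\end{abstract}

\section{Introduction}
\subsection{The problem and known results}
This paper deals with blow-up solutions of
\begin{equation}\label{wave}
\partial_t^2u=\partial_x^2u+|u|^{p-1}u,\qquad (u,\partial_tu)(0)=(u_0,u_1),
\end{equation}
where $x\in\R$, $u(x,t)\in\mathbb C$ and $p>1$. The data lie in $H^1_{loc,u}\times L^2_{loc,u}$, which means that their $H^1\times L^2$ norms on unit intervals are uniformly bounded. Real-valued solutions are a particular case. Throughout the paper,
$$\alpha=\frac2{p-1},\qquad \kappa_0=\big(\alpha(\alpha+1)\big)^{\alpha/2},\qquad \kappa(\delta,y)=\kappa_0\frac{(1-\delta^2)^{\alpha/2}}{(1+\delta y)^{\alpha}}.$$

A blow-up solution is defined on its maximal influence domain $D_u=\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz. A point $x_0$ is non-characteristic if, for some $\delta_0\in(0,1)$, the cone $\{0\le t\le T(x_0)-\delta_0|x-x_0|\}$ with its vertex removed lies in $D_u$. We write $\mathcal R$ for the set of these points. The self-similar variables at $x_0$ are
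$$w_{x_0}(y,s)=(T(x_0)-t)^\alpha u(x,t),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),$$
and the associated energy norm is
$$\|q\|_{\mathcal H}^2=\int_{-1}^1\big(|q_1|^2+(1-y^2)|q_1'|^2+|q_2|^2\big)(1-y^2)^\alpha\,dy .$$

In the real case, Caffarelli and Friedman \cite{CF} proved that $T$ is $C^1$ under restrictions on the data. For general data, Merle and Zaag found the blow-up profile on $\mathcal R$ in \cite{MZ1}, and showed in \cite{MZ2} that $\mathcal R$ is open and that $T$ is $C^1$ there. Nouaili \cite{N} improved this to $C^{1,\mu}$ for some $\mu>0$. In the complex case, the profile was obtained by Azaiez \cite{A1} through a trapping theorem, and the regularity results were extended in \cite{A2}. We refer to Azaiez and Zaag \cite{AZ} for vector-valued solutions, to Azaiez, Jendrej and Zaag \cite{AJZ} for characteristic points in the complex case, and to Zaag \cite{Z} for a recent survey. Our starting point is the following statement.

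\begin{propp}\label{known}{\bf (Existence of the blow-up profile; Azaiez \cite{A1,A2})}
There is $\mu=\mu(p)\in(0,1)$ with the following property. For any blow-up solution of \eqref{wave}, the set $\mathcal R$ is open, $T\in C^{1,\mu}_{loc}(\mathcal R)$ and $|T'|<1$ on $\mathcal R$. Moreover, there is a real function $\theta\in C^\mu_{loc}(\mathcal R)$, called the phase, such that
$$q_x(s):=\big(w_x(s)-e^{i\theta(x)}\kappa(T'(x),\cdot),\ \partial_sw_x(s)\big)$$
satisfies
\begin{equation}\label{old}
\|q_x(s)\|_{\mathcal H}=O(e^{-\mu s})\quad\mbox{as }s\to\infty,\mbox{ locally uniformly in }x\in\mathcal R.
\end{equation}
\end{propp}

For fixed $x$, estimate \eqref{old} is the blow-up profile theorem of \cite{A1}. That theorem also gives $q_x(s)\to0$ in $H^1\times L^2(-1,1)$, with no rate. The other assertions are in \cite[Theorem 1 and Section 2, Step 4]{A2}. The exponent $\mu$ is not explicit.

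Much more is known for very regular real solutions. Solutions with a prescribed spacelike blow-up surface were built by Kichenassamy and Littman \cite{KiL} in the analytic class (see also \cite{Ki}), and by Cazenave, Martel and Zhao \cite{CMZ} for sufficiently differentiable surfaces. In one dimension, Killip and Visan \cite{KV} treat $C^\infty$ curves, as well as $C^m$ curves when $m>3+2\alpha$ and $2\alpha\notin\mathbb N$. Recently, Kadar and Li \cite{KL} developed a scattering and stability theory in every dimension, from which they deduce that the non-characteristic part of the blow-up curve of a smooth real solution is smooth. Their theory loses derivatives: data in $H^{m+2}\times H^{m+1}$ near the ODE solution, with $m$ large, give a surface of class $H^{m-202(1+\alpha)}$. In particular, it does not reach the energy class.

Our aim is to replace the regularity and the rate in Proposition \ref{known} by optimal ones.

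\subsection{Regularity of the blow-up curve and of the phase}
It turns out that no derivative is lost. The curve is smoother than the solution by exactly $1+\alpha$ derivatives, and the phase by exactly $\alpha$ derivatives.

\begin{theo}\label{threg}{\bf (Characterization of the non-characteristic blow-up curves and phases)}
Let $p>1$ and let $n\ge0$ be an integer.

\noindent(i) Let $u$ be a blow-up solution of \eqref{wave} and $x_0\in\mathcal R$. If $n\ge1$, assume that $u\in H^{n+1}_{loc}(\mathcal V\cap D_u)$ for some open neighborhood $\mathcal V$ of $(x_0,T(x_0))$. Then, near $x_0$,
$$T\in H^{n+2+\alpha}\qquad\mbox{and}\qquad\theta\in H^{n+1+\alpha}.$$
In particular, every blow-up solution satisfies $T\in H_{loc}^{\frac{2p}{p-1}}(\mathcal R)$ and $\theta\in H_{loc}^{\frac{p+1}{p-1}}(\mathcal R)$.

\noindent(ii) Conversely, let $T_*\in H^{n+2+\alpha}$ and $\theta_*\in H^{n+1+\alpha}$ be real functions defined near $x_0$, with $|T_*'(x_0)|<1$. Then there are a constant $t_0$ and compactly supported data in $H^{n+1}\times H^n$ whose solution satisfies the hypotheses of (i), with $T=T_*-t_0$ and $\theta=\theta_*$ near $x_0$. If $\theta_*\equiv0$, the data can be taken real.
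\end{theo}

\rem For the cubic equation with finite-energy data, the curves are exactly the spacelike $H^3$ curves, and the phases are exactly the $H^2$ functions. For any $p$, $T$ is at least $C^{1,1/2}$ on $\mathcal R$. It is $C^2$ there for every solution if and only if $p<5$.

\rem The assumption in (i) is qualitative: no bound is required as $t\to T(x)$. If $u$ is $C^\infty$ in $\mathcal V\cap D_u$, it follows that $T$ and $\theta$ are $C^\infty$ near $x_0$, which extends the one-dimensional smoothness result of \cite{KL} to complex solutions. Higher dimensions, auxiliary scattering data and continuous dependence, all treated in \cite{KL}, are not addressed here.

\subsection{Blow-up profile}
The estimates behind Theorem \ref{threg} give the sharp form of the profile theorem of \cite{A1}. Set
$$\gamma_p(s)=\begin{cases}e^{-s}&\mbox{if }1<p<5,\\ \sqrt s\,e^{-s}&\mbox{if }p=5,\\ e^{-\frac{p+3}{2(p-1)}s}&\mbox{if }p>5.\end{cases}$$

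\begin{theo}\label{thprof}{\bf (Sharp convergence to the blow-up profile)}

\noindent(i) {\bf (Rate)} For any blow-up solution of \eqref{wave},
$$\|q_x(s)\|_{H^1\times L^2(-1,1)}=O(\gamma_p(s))\quad\mbox{as }s\to\infty,\mbox{ locally uniformly in }x\in\mathcal R.$$
(ii) {\bf (Next term)} If $p<5$, $x_0\in\mathcal R$ and $\delta=T'(x_0)$, then, uniformly for $|y|<1$,
$$w_{x_0}(y,s)=e^{i\theta(x_0)}\kappa(\delta,y)\big(1+e^{-s}\Psi(y)+o(e^{-s})\big),$$
where
$$\Psi(y)=\frac{T''(x_0)}{(1-\delta^2)^2}\left(\frac{1+\delta y}{p+3}-\frac{(y+\delta)^2}{(p-1)(1+\delta y)}\right)+i\,\theta'(x_0)\,\frac{y+\delta}{1-\delta^2}.$$
(iii) {\bf (Optimality)} For any $p>1$ and any positive function $\varepsilon$ with $\varepsilon(s)\to0$ as $s\to\infty$, there is a solution with compactly supported data in $H^1\times L^2$ such that $0\in\mathcal R$ and
$$\limsup_{s\to\infty}\frac{\|q_0(s)\|_{\mathcal H}}{\varepsilon(s)\gamma_p(s)}=+\infty .$$
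\end{theo}

\rem The upper bound holds in the unweighted norm, and the lower bound in the weaker norm of $\mathcal H$. Thus, the supremum of the exponents for which \eqref{old} holds is $\min\big(1,\frac{p+3}{2(p-1)}\big)$, and it is attained unless $p=5$. This concerns solutions of \eqref{wave}. We make no claim on the best exponent in the trapping theorem of \cite{A1}, where $w$ is only assumed to take its values in $\mathcal H$.

\medskip
Let us describe the method. We straighten the blow-up curve by a conformal map, as Killip and Visan \cite{KV} do for their construction, and we take the logarithm of the solution. The resulting equation is Fuchsian, in the spirit of \cite{KiL,Ki}. At each frequency, its linear part is a pair of Bessel operators. That such operators shift Sobolev exponents is familiar for linear waves near cosmological singularities (see Li \cite{Li}). The derivative nonlinearity is a null form, which we estimate along characteristics, as is classical for wave maps in one dimension (see Keel and Tao \cite{KT}).

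The main new point is that the unknown curve enters the equation as a source term. Since the solution contains no singular mode, this source obeys a solvability condition. We show that this condition is an elliptic equation for the slope of the curve, and we run a bootstrap on it in a scale of spaces where nothing is lost.

In Section 2, we introduce the conformal variables and the function spaces. Section 3 is about the linearized operator. Theorems \ref{threg} and \ref{thprof} are proved in Sections 4 and 5. The product estimates are proved in the appendix.

\section{Formulation of the problem in conformal variables}
\subsection{Straightening the blow-up curve}
Let $T$ be $C^1$ near $x_0$ with $|T'|<1$, and let $\theta$ be continuous. Denote by $X\mapsto\mathsf x(X)$ the inverse of $x\mapsto\int_{x_0}^x\sqrt{1-T'^2}$, and set
$$h(X)=\operatorname{arctanh}T'(\mathsf x(X)),\qquad\vartheta(X)=\theta(\mathsf x(X)),$$
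so that $\mathsf x'=\cosh h$. Recall that in dimension $d$, a $C^1$ diffeomorphism of class $H^m_{loc}$, with $m>1+\frac d2$ real, has an inverse of the same class and preserves $H^{m'}_{loc}$ for $0\le m'\le m$ (see \cite{IKT}). Therefore, for any $\sigma>1$,
\begin{equation}\label{equiv}
T',\theta\in H^\sigma\mbox{ near }x_0\iff h,\vartheta\in H^\sigma\mbox{ near }0.
\end{equation}
Define $(x,t)=\Phi(X,\tau)$ by
\begin{equation}\label{Phi}
x+t=x_0+T(x_0)+\int_0^{X-\tau}e^{h},\qquad x-t=x_0-T(x_0)+\int_0^{X+\tau}e^{-h}.
\end{equation}
This is a local $C^1$ diffeomorphism, which sends $\{\tau=0\}$ to the graph of $T$ and $\{\tau>0\}$ below it. We write
$$\partial_\pm=\partial_\tau\pm\partial_X,\qquad\Box=\partial_+\partial_-,\qquad Q(f,g)=\tfrac12(\partial_+f\,\partial_-g+\partial_-f\,\partial_+g),$$
$$\Lambda h(X,\tau)=h(X-\tau)-h(X+\tau).$$
Since $\Phi$ acts separately on each null coordinate, a continuous function $u$ solves the wave equation in \eqref{wave} if and only if $U=u\circ\Phi$ solves
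\begin{equation}\label{eqU}
\Box U=e^{\Lambda h}|U|^{p-1}U
\end{equation}
(integrate both equations over characteristic rectangles). For $v=\kappa_0^{-1}\tau^\alpha U$, this reads
\begin{equation}\label{eqv}
\tau^2\Box v-2\alpha\tau\partial_\tau v=\alpha(\alpha+1)\big(e^{\Lambda h}|v|^{p-1}-1\big)v.
\end{equation}
If $v=e^\phi$ with $\phi\in C^0\cap H^1_{loc}$, the identity $\Box v=v(\Box\phi+Q(\phi,\phi))$ makes \eqref{eqv} equivalent to
\begin{equation}\label{eqphi}
L\phi=\alpha(\alpha+1)\Lambda h+N(\phi,h),
\end{equation}
where
\begin{align*}
L\phi&=\tau^2(\Box+1)\phi-2\alpha\tau\partial_\tau\phi-2(\alpha+1)\re\phi,\\
N(\phi,h)&=\tau^2\phi-\tau^2Q(\phi,\phi)+\alpha(\alpha+1)(e^r-1-r),\qquad r=\Lambda h+(p-1)\re\phi .
\end{align*}
The term $\tau^2\phi$ was added on both sides to avoid a separate discussion of small frequencies.

Let us relate these variables to the self-similar variables $(y,s)$ at $x_1=\mathsf x(X_1)$. By \eqref{Phi},
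\begin{equation}\label{ys}
e^{-s}(1+y)=\int_{X_1}^{X+\tau}e^{-h},\qquad e^{-s}(1-y)=\int_{X-\tau}^{X_1}e^{h}.
\end{equation}
Thus $\{|y|<1\}$ corresponds to $\{|X-X_1|<\tau\}$. In this cone, we have $e^{-s}\simeq\tau$, $|\nabla_{y,s}f|\simeq\tau|\nabla_{X,\tau}f|$ and $dy\,ds\simeq\tau^{-2}dX\,d\tau$, where $\simeq$ means that the ratio is bounded above and below, uniformly for small $X_1$ and $\tau$. Introducing
\begin{equation}\label{ell}
\ell=e^{-s}\frac{1+T'(x_1)y}{\sqrt{1-T'(x_1)^2}}=\frac12\int_{X_1}^{X+\tau}e^{h(X_1)-h}+\frac12\int_{X-\tau}^{X_1}e^{h-h(X_1)},
\end{equation}
we get, in the same cone,
\begin{gather}
\frac{w_{x_1}(y,s)}{e^{i\theta(x_1)}\kappa(T'(x_1),y)}=\Big(\frac\ell\tau\Big)^\alpha e^{-i\vartheta(X_1)}v(X,\tau),\label{dict}\\
\Big|\frac\ell\tau-1\Big|+\tau\Big|\nabla_{X,\tau}\frac\ell\tau\Big|\le C\sup_{|X'-X_1|\le2\tau}|h(X')-h(X_1)|.\label{ellest}
\end{gather}

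\subsection{Function spaces}
We consider functions on $\R\times(0,1)$. A hat denotes the unitary Fourier transform in $X$, and $k=(1+\xi^2)^{1/2}$. For $0<\lambda\le1$ and $\sigma\ge0$, we set
$$S_\lambda=\R\times(\tfrac\lambda2,\lambda),\qquad\underline\sigma=\min(\sigma,1),\qquad W_\sigma(z)=z^{\underline\sigma}(1+z)^{\sigma-\underline\sigma},$$
$$[F]_\lambda=\sup_{X_1\in\R}\frac1\lambda\|F\|_{L^2(S_\lambda\cap\{|X-X_1|<\lambda\})},\qquad
\|F\|_{\sigma,\lambda}^2=\frac1\lambda\int_{\lambda/2}^\lambda\int_\R\frac{k^{2\sigma}|\hat F(\xi,\tau)|^2}{W_\sigma(\lambda k)^2}\,d\xi\,d\tau .$$
The space $Y^\sigma$ is defined by the norm $\|F\|_{Y^\sigma}=\sup_{0<\lambda\le1}\|F\|_{\sigma,\lambda}$. Constants never depend on $\lambda$.

The weight $k^\sigma/W_\sigma(\lambda k)$ equals $\lambda^{-\underline\sigma}(\lambda+k^{-1})^{\underline\sigma-\sigma}$. Hence,
\begin{gather}
C^{-1}\|F\|_{\sigma,\lambda}\le\|F\|_{\sigma',\lambda}\le\lambda^{\sigma-\sigma'}\|F\|_{\sigma,\lambda}\qquad(\sigma\le\sigma'),\label{mono}\\
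\|F\|_{\sigma,\lambda}\le\min\big(\lambda^{-\underline\sigma}\|\langle\partial_X\rangle^{\sigma-\underline\sigma}F\|_{0,\lambda},\ \lambda^{-\sigma}\|F\|_{0,\lambda}\big),\label{min}
\end{gather}
where $\langle\partial_X\rangle$ is the multiplier with symbol $k$. Fix $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. On $S_\lambda$, we split $F=F^\flat+F^\sharp$ with $\widehat{F^\flat}=\varphi(\lambda\xi)\hat F$. Then,
\begin{equation}\label{split}
\|F\|_{\sigma,\lambda}\simeq\lambda^{-\underline\sigma}\|\langle\partial_X\rangle^{\sigma-\underline\sigma}F^\flat\|_{0,\lambda}+\lambda^{-\sigma}\|F^\sharp\|_{0,\lambda}.
\end{equation}
By \eqref{min} and \eqref{split}, multiplication by a function of $C_c^\infty(\R^2)$ is bounded for $\|\cdot\|_{\sigma,\lambda}$.

For $\sigma\ge1$, let
$$\omega_\sigma(\lambda)=\lambda\Big(\int_{|\xi|\le2/\lambda}k^{2-2\sigma}d\xi\Big)^{1/2}\simeq
\begin{cases}\lambda^{\sigma-1/2}&\mbox{if }\sigma<3/2,\\ \lambda\sqrt{\log(2/\lambda)}&\mbox{if }\sigma=3/2,\\ \lambda&\mbox{if }\sigma>3/2.\end{cases}$$
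Note that $\omega_\sigma(\lambda)\le C\lambda^{1/2}$, and that $\omega_{1+\alpha}(e^{-s})\simeq\gamma_p(s)$ for $s\ge1$. Applying the Cauchy--Schwarz inequality in $\xi$ to $F^\flat$ and to $g$, and using $[F^\sharp]_\lambda\le\lambda^{-1/2}\|F^\sharp\|_{0,\lambda}$, we get for $\sigma\ge1$
\begin{equation}\label{sob}
[F]_\lambda\le C\omega_\sigma(\lambda)\|F\|_{\sigma,\lambda},\qquad\sup_{|X-X'|\le2\lambda}|g(X)-g(X')|\le C\omega_\sigma(\lambda)\|g\|_{H^\sigma(\R)}.
\end{equation}
These norms will be applied to the vectors
$$Df=(\tau\partial_Xf,\ \tau\partial_\tau f,\ \tau^2\Box f),\qquad\bar Df=(f,\ Df),\qquad\D f=(\re f,\ \tau f,\ Df).$$

\begin{lem}\label{prod}{\bf (Pointwise and product estimates)} Let $\|\cdot\|_\infty$ be the norm of $L^\infty(S_\lambda)$.

\noindent(i) If $[Df]_\lambda<\infty$, there are functions $f_\pm$ such that $|\tau\partial_\pm f|\le f_\pm(X\pm\tau)$ a.e.\ on $S_\lambda$, and $\int_Jf_\pm^2\le C\lambda[Df]_\lambda^2$ for any interval $J$ of length $\lambda$. Moreover, $\|f\|_\infty\le C[\bar Df]_\lambda$ and
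$$|f(P)-f(P')|\le C[Df]_\lambda\big(|P-P'|/\lambda\big)^{1/2}\quad\mbox{for }P,P'\in S_\lambda,\ |P-P'|\le4\lambda .$$
(ii) We have
\begin{align*}
[\tau^2Q(f,g)]_\lambda&\le C[Df]_\lambda[Dg]_\lambda,&\|\tau^2Q(f,g)\|_{0,\lambda}&\le C[Df]_\lambda\|Dg\|_{0,\lambda},\\
[\bar D(fg)]_\lambda&\le C[\bar Df]_\lambda[\bar Dg]_\lambda,&\|\bar D(fg)\|_{0,\lambda}&\le C[\bar Df]_\lambda\|\bar Dg\|_{0,\lambda}.
\end{align*}
(iii) For any $\sigma\ge0$,
\begin{align*}
\|fg\|_{\sigma,\lambda}&\le C\big(\|f\|_\infty\|g\|_{\sigma,\lambda}+\|g\|_\infty\|f\|_{\sigma,\lambda}\big),\\
\|\tau^2Q(f,g)\|_{\sigma,\lambda}&\le C\big([Df]_\lambda\|Dg\|_{\sigma,\lambda}+[Dg]_\lambda\|Df\|_{\sigma,\lambda}\big).
\end{align*}
\end{lem}
\begin{proof}See Appendix \ref{app}.\end{proof}

Suppose that $Df\in Y^\sigma$ with $\sigma\ge1$. Using \eqref{sob} and summing the last estimate of (i) over dyadic scales, we see that $f$ extends continuously to $\tau=0$, and that
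\begin{equation}\label{trace}
|f(X,\tau)-f(X_1,0)|\le C\omega_\sigma(\tau)\|Df\|_{Y^\sigma}\quad\mbox{for }|X-X_1|\le\tau .
\end{equation}

\subsection{A first estimate}
By a \emph{cut-off}, we mean a function $\chi(X,\tau)=\chi_0(X)\chi_0(\tau)$, where $\chi_0\in C_c^\infty((-1,1),[0,1])$ equals $1$ near $0$. We call it \emph{small} if its support is small enough. The words \emph{near the origin} refer to the part of a neighborhood of $(0,0)$ where $\tau>0$. Note that the property $\D f\in Y^\sigma$ is preserved when $f$ is multiplied by a real function of $C^\infty_c(\R^2)$.

\begin{lem}\label{first}{\bf (Proposition \ref{known} in conformal variables)}
Let $u$ be a blow-up solution and $x_0\in\mathcal R$. Then $h\in C^\mu$ near $0$. Near the origin, $v=e^\phi$, where $\phi$ solves \eqref{eqphi}, is continuous up to $\tau=0$, and $\phi(X,0)=i\vartheta(X)$. For any small cut-off, $[\D(\chi\phi)]_\lambda\le C\lambda^\mu$.
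\end{lem}
\begin{proof}
The claim on $h$ follows from Proposition \ref{known}. Take $X_1$ and $\lambda$ small. On the box $S_\lambda\cap\{|X-X_1|<\lambda/4\}$, we have $|y|\le1-c$ for some fixed $c>0$, by \eqref{ys}. The weights of $\mathcal H$ are bounded from below there. Hence, \eqref{old}, \eqref{dict} and \eqref{ellest} show that $|v-e^{i\vartheta(X_1)}|\le C\lambda^\mu$ on this box, and that the quadratic mean of $\tau\nabla v$ on it is at most $C\lambda^\mu$.

It follows that $v$ extends continuously to $\tau=0$ with the value $e^{i\vartheta}$. So it has a logarithm $\phi$ as stated, and $|\re\phi|\le C\tau^\mu$. Since $|\Lambda h|\le C\tau^\mu$, equation \eqref{eqv} gives $[D(\chi v)]_\lambda\le C\lambda^\mu$ for small cut-offs. We conclude with $\nabla\phi=\nabla v/v$, $\Box\phi=\Box v/v-Q(v,v)/v^2$ and the first estimate of Lemma \ref{prod} (ii).
\end{proof}

\section{The linearized operator around the ODE solution}
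Given $F$ on $\R\times(0,1)$, we write $F_\xi(z)=\hat F(\xi,z/k)$ for $0<z<k$, and $F_\xi(z)=0$ for $z\ge k$. The equation $L\psi=F$ splits into
\begin{equation}\label{modes}
\mathcal B_1(\re\psi)_\xi=(\re F)_\xi,\qquad\mathcal B_0(\im\psi)_\xi=(\im F)_\xi\qquad(0<z<k),
\end{equation}
where
$$\mathcal B_jf=z^2f''-2\alpha zf'+\big(z^2-2j(\alpha+1)\big)f,\qquad j\in\{0,1\}.$$
We first study $\mathcal B_j$. Then, we derive a right inverse and a smoothing property for $L$.

\subsection{The Bessel operators $\mathcal B_0$ and $\mathcal B_1$}
The substitution $f=z^{\alpha+1/2}g$ turns $\mathcal B_jf=0$ into Bessel's equation of order $\nu=\alpha+\frac12+j$. Let $A_j$ and $B_j$ be the real multiples of $z^{\alpha+1/2}J_\nu(z)$ and $z^{\alpha+1/2}Y_\nu(z)$ such that
$$z^jB_j(z)\to1\mbox{ as }z\to0,\qquad A_j'B_j-A_jB_j'=z^{2\alpha}.$$
The classical asymptotics of Bessel functions (see \cite{W}) give
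\begin{equation}\label{bessel}
\begin{aligned}
&|A_j|+z|A_j'|\le Cz^{2\alpha+1+j},\quad|B_j|+z|B_j'|\le Cz^{-j},\quad|B_0'|\le C&&\mbox{for }z\le1,\\
&|A_j|+|A_j'|+|B_j|+|B_j'|\le Cz^\alpha&&\mbox{for }z\ge1.
\end{aligned}
\end{equation}
For the bound on $B_0'$, note that it is a multiple of $z^{\alpha+1/2}Y_{\alpha-1/2}(z)$. Set $\rho_j=z^{-2\alpha-2}A_j$, which belongs to $L^1(0,\infty)$. The solutions of $\mathcal B_jf=F$ are given by
\begin{equation}\label{voc}
f=aA_j+bB_j,\quad f'=aA_j'+bB_j',\qquad a'=z^{-2\alpha-2}B_jF,\quad b'=-\rho_jF.
\end{equation}
For $\sigma>0$, we introduce
$$M_\sigma(F)=\sup_{0<z\le1}\int_{z/2}^z\frac{|F(\zeta)|}{W_\sigma(\zeta)}\frac{d\zeta}\zeta+\int_1^\infty\frac{|F(\zeta)|}{W_\sigma(\zeta)}\frac{d\zeta}\zeta .$$

\begin{lem}\label{ode}{\bf (Estimates for $\mathcal B_j$)} Assume that $\sigma>0$ and $M=M_\sigma(F)<\infty$.

\noindent(i) If $\sigma\ge1+\alpha$, the solution \eqref{voc} with $a(1)=b(0)=0$ is well defined and satisfies
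\begin{equation}\label{odeest}
(1+z)|f|+z|f'|\le CMW_\sigma(z)\quad\mbox{for all }z>0.
\end{equation}
(ii) If $\sigma\le1+\alpha$, then $\int_0^\infty|\rho_jF|\le CM$. Let $f$ be a solution which vanishes for large $z$. Then,
\begin{equation}\label{lim}
\lim_{z\to0}z^jf(z)=\int_0^\infty\rho_jF\,dz .
\end{equation}
If this limit is zero, then \eqref{odeest} holds. If $j=0$, we have in any case $z|f|+z|f'|\le CMW_\sigma(z)$.
\end{lem}
\begin{proof}
For $z\le1$, we have $|b'|\le Cz^{j-1}|F|$ and $|a'|\le Cz^{-j-2\alpha-2}|F|$. Since $0<\underline\sigma<2\alpha+1$, a summation over dyadic intervals shows that $b(0)$ exists and that
$$|b(z)-b(0)|\le CMz^{j+\underline\sigma},\qquad|a(z)-a(1)|\le CMz^{\underline\sigma-j-2\alpha-1}.$$
Together with \eqref{bessel}, this gives
\begin{equation}\label{smallz}
|f-b(0)B_j|+z|f'-b(0)B_j'|\le C(M+|a(1)|)z^{\underline\sigma}\quad\mbox{for }z\le1 .
\end{equation}
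For $z\ge1$, we have
$$|a'|+|b'|\le Cz^{-\alpha-2}|F|\le Cz^{\sigma-\alpha-1}\frac{|F|}{zW_\sigma}.$$
In case (i), the power $z^{\sigma-\alpha-1}$ is nondecreasing, and we integrate from $1$. In case (ii), it is nonincreasing. This gives the bound on $\int|\rho_jF|$, and we integrate from infinity, where $a$ and $b$ vanish. In both cases, $|a|+|b|\le CMz^{\sigma-\alpha-1}$ for $z\ge1$, which proves \eqref{odeest} for $z\ge1$ and $|a(1)|\le CM$. In case (ii), we also have $b(0)=\int_0^\infty\rho_jF$. The remaining claims follow from \eqref{smallz}, using $|B_0|+|B_0'|\le C$ on $(0,1]$ for the last one.
\end{proof}

The two cases meet at $\sigma=1+\alpha$. This is the origin of the exponents in Theorem \ref{threg}.

\begin{lem}\label{nondeg}{\bf (Non-degeneracy)} It holds that $\int_0^\infty\rho_1(z)\sin z\,dz\ne0$.
\end{lem}
\begin{proof}
The function $\rho_1$ is a nonzero multiple of $z^{-\nu}J_\nu$ with $\nu=\alpha+\frac32$. Hence, $\rho_1(0)\ne0$ and $(z\rho_1)''+z\rho_1=-(2\alpha+2)\rho_1'$. Multiply by $\cos z$ and integrate. Since $z\rho_1$ and $(z\rho_1)'$ tend to $0$ at infinity, we get
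$$-\rho_1(0)=(2\alpha+2)\Big(\rho_1(0)-\int_0^\infty\rho_1\sin z\,dz\Big).$$
The integral is therefore equal to $\frac{2\alpha+3}{2\alpha+2}\rho_1(0)$.
\end{proof}

\subsection{A right inverse of $L$}
For $\sigma>0$, source terms will be measured in the space $Y^\sigma_*$ with norm
$$\|F\|_{Y^\sigma_*}=\|F\|_{Y^\sigma}+\|k^\sigma M_\sigma(F_\xi)\|_{L^2_\xi}.$$
Taking real or imaginary parts does not increase this norm. We will use two criteria. First, the Minkowski and Cauchy--Schwarz inequalities bound the last term by $C\sum_{m\ge0}\|F\|_{\sigma,2^{-m}}$. With \eqref{mono}, this gives
\begin{equation}\label{crit1}
\|F\|_{Y_*^{\sigma'}}\le C\sup_{0<\lambda\le1}\lambda^{-\eta}\|F\|_{\sigma,\lambda}\qquad\mbox{if }0\le\sigma\le\sigma'<\sigma+\eta,\ \sigma'>0 .
\end{equation}
Second, if $0\le\eta<\underline\sigma$, the function $\min(z,z^\eta)$ is at most $W_\sigma(z)$ and has finite $M_\sigma$. Hence,
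\begin{equation}\label{crit2}
|\hat F(\xi,\tau)|\le\min\big(\tau k,(\tau k)^\eta\big)\beta(\xi)\quad\Longrightarrow\quad\|F\|_{Y_*^\sigma}\le C\|k^\sigma\beta\|_{L^2}.
\end{equation}
Since $\widehat{\Lambda g}=-2i\sin(\tau\xi)\hat g$, the case $\eta=0$ gives
\begin{equation}\label{Lam}
\|\Lambda g\|_{Y_*^\sigma}\le C\|g\|_{H^\sigma}\quad(\sigma>0),\qquad\mbox{and clearly}\quad\|\Lambda g\|_{Y^0}\le C\|g\|_{L^2}.
\end{equation}
Finally, if $L\psi=F$, we have the implication
\begin{equation}\label{toY}
|\widehat{\re\psi}|+\tau k|\hat\psi|+\tau|\partial_\tau\hat\psi|\le W_\sigma(\tau k)\beta(\xi)\quad\Longrightarrow\quad\|\D\psi\|_{Y^\sigma}\le C\big(\|k^\sigma\beta\|_{L^2}+\|F\|_{Y^\sigma}\big).
\end{equation}
Indeed, the hypothesis controls every component of $\D\psi$ except $\tau^2\Box\psi$, and the equation gives that one.

\begin{prop}\label{inv}{\bf (Solving from the blow-up curve)}

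\noindent(i) There is an $\R$-linear operator $\mathcal S$, which commutes with $\partial_X$ and preserves real functions, such that for all $\sigma\ge1+\alpha$ and $F\in Y_*^\sigma$,
$$L\mathcal SF=F,\qquad\|\D\mathcal SF\|_{Y^\sigma}\le C\|F\|_{Y_*^\sigma},\qquad\mathcal SF(\cdot,\tau)\to0\mbox{ in }L^2\mbox{ as }\tau\to0.$$
(ii) For real $\vartheta\in H^{1+\alpha}(\R)$, define $\mathcal P\vartheta$ by $\widehat{\mathcal P\vartheta}=B_0(\tau k)\hat\vartheta$. Then,
$$L(i\mathcal P\vartheta)=0,\qquad\|\D(i\mathcal P\vartheta)\|_{Y^{1+\alpha}}\le C\|\vartheta\|_{H^{1+\alpha}},\qquad\mathcal P\vartheta(\cdot,\tau)\to\vartheta\mbox{ in }L^2\mbox{ as }\tau\to0.$$
\end{prop}
\begin{proof}
(i) We solve both equations in \eqref{modes} with Lemma \ref{ode} (i). The kernels are real and even in $\xi$, so each of them maps real functions to real functions. The estimate follows from \eqref{toY}. The limit follows from \eqref{odeest} and $W_\sigma(\tau k)\le C\tau k^\sigma$.

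(ii) By \eqref{bessel}, $z|B_0|+z|B_0'|\le CW_{1+\alpha}(z)$. We conclude with \eqref{toY} and dominated convergence.
\end{proof}

\subsection{A smoothing property}
The following result is the key step. It improves the regularity of the solution and of the source $g$ at the same time.

\begin{prop}\label{smooth}{\bf (Gain of regularity)}
Let $0\le\sigma<\sigma'\le1+\alpha$ and $\sigma'-\sigma<\eta\le1$. Assume that $\D\psi\in Y^\sigma$, that $g\in H^\sigma(\R)$ is real, that $\|F\|_{\sigma,\lambda}\le C\lambda^\eta$ for all $\lambda$, and that
$$L\psi=\alpha(\alpha+1)\Lambda g+F\quad\mbox{near the origin}.$$
Then, for any small cut-off, $\chi_0g\in H^{\sigma'}$ and $\D(\chi\psi)\in Y^{\sigma'}$. Moreover, $\lim_{\tau\to0}\widehat{\chi\psi}(\xi,\tau)$ exists for a.e.\ $\xi$, and is the Fourier transform of a function in $H^{\sigma'}$.
\end{prop}
\begin{proof}
We localize the equation, then estimate $g$, and finally estimate $\psi$.

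\medskip\noindent{\bf Step 1: Localization.} On $\R\times(0,1)$, we have
\begin{equation}\label{loc}
L(\chi\psi)=\alpha(\alpha+1)\chi_0(\tau)\Lambda(\chi_0g)+G,\qquad G=\chi F+G_1+\alpha(\alpha+1)G_2,
\end{equation}
where
$$G_1=2\tau^2Q(\chi,\psi)+(\tau^2\Box\chi-2\alpha\tau\partial_\tau\chi)\psi,\qquad G_2=\chi\Lambda g-\chi_0(\tau)\Lambda(\chi_0g).$$
We claim that $G\in Y_*^{\sigma'}$. As $\partial_\tau\chi$ vanishes for small $\tau$, the function $G_1/\tau$ is a combination of the components of $\D\psi$ with coefficients in $C_c^\infty$. Hence, $\|\chi F+G_1\|_{\sigma,\lambda}\le C\lambda^\eta$, and \eqref{crit1} applies to this part.

Next, the inequality $|\sin\tau\xi-\sin\tau\xi'|\le\tau|\xi-\xi'|$ gives $|\hat G_2|\le C\tau\beta(\xi)$, where $\beta=|\xi\hat\chi_0|*|\hat g|$ satisfies $k^\sigma\beta\in L^2$. If $\sigma=0$, then $\|G_2\|_{0,\lambda}\le C\lambda$ and \eqref{crit1} applies again. If $\sigma>0$, we set $\eta'=\sigma'-\sigma<\min(\sigma',1)$. Since $\tau\le k^{-\eta'}\min(\tau k,(\tau k)^{\eta'})$, we get $G_2\in Y_*^{\sigma'}$ from \eqref{crit2}. The claim is proved.

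\medskip\noindent{\bf Step 2: The solvability condition.} For a.e.\ $\xi$, Lemma \ref{ode} (ii) applies to $f=(\re\chi\psi)_\xi$, with $j=1$ and exponent $\sigma'$. Since $\re\chi\psi$ lies in $Y^0$ and has bounded support, the mean of $|f|$ over $(z/2,z)$ stays bounded as $z\to0$. The limit \eqref{lim} is therefore zero. By \eqref{loc}, this means that
$$2i\alpha(\alpha+1)I(\xi)\,\widehat{\chi_0g}(\xi)=\int_0^\infty\rho_1\,(\re G)_\xi\,dz,\qquad I(\xi)=\int_0^\infty\rho_1(z)\chi_0\Big(\frac zk\Big)\sin\Big(\frac{z\xi}k\Big)dz.$$
By dominated convergence and Lemma \ref{nondeg}, $I(\xi)$ has nonzero limits as $\xi\to\pm\infty$. Thus, $|\widehat{\chi_0g}(\xi)|\le CM_{\sigma'}((\re G)_\xi)$ for a.e.\ large $|\xi|$. By Step 1, $\chi_0g\in H^{\sigma'}$.

\medskip\noindent{\bf Step 3: Conclusion.} By Step 2 and \eqref{Lam}, the whole right-hand side of \eqref{loc} is in $Y_*^{\sigma'}$. Applying Lemma \ref{ode} (ii) to the real and imaginary parts, then \eqref{toY}, we get $\D(\chi\psi)\in Y^{\sigma'}$. As $z\to0$, $(\re\chi\psi)_\xi$ tends to $0$ by \eqref{odeest}, while $(\im\chi\psi)_\xi$ has a limit bounded by $CM_{\sigma'}((\im G)_\xi)$ by \eqref{lim}. This gives the last assertion.
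\end{proof}

\section{Characterization of the blow-up curves and phases}
This section is devoted to Theorem \ref{threg}. We write $f^{(m)}=\partial_X^mf$, and we let $\mathcal X_n$ be the real Banach space with norm
$$\|\phi\|_{\mathcal X_n}=\sum_{m=0}^n\|\D\phi^{(m)}\|_{Y^{1+\alpha}}.$$

\subsection{Control of the nonlinear term}
\begin{lem}\label{nonlin}{\bf (The nonlinear term gains a power of $\lambda$)} Let $h$ be a real function on $\R$.

\noindent(i) If $\sigma\ge0$, $h\in H^\sigma\cap C^\mu$, $\D\phi\in Y^\sigma$ and $[\D\phi]_\lambda\le C\lambda^\mu$, then $\|N(\phi,h)\|_{\sigma,\lambda}\le C\lambda^\mu$.

\noindent(ii) If $h\in H^{n+1+\alpha}$, then, for $m\le n$ and $\phi,\tilde\phi$ in a bounded subset of $\mathcal X_n$,
$$\|N(\phi,h)^{(m)}\|_{1+\alpha,\lambda}\le C\lambda^{1/2},\qquad\|N(\phi,h)^{(m)}-N(\tilde\phi,h)^{(m)}\|_{1+\alpha,\lambda}\le C\lambda^{1/2}\|\phi-\tilde\phi\|_{\mathcal X_n}.$$
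(iii) Let $n\ge1$ and $0\le\sigma\le1+\alpha$. If $h\in H^{n+\alpha}$, $\phi\in\mathcal X_{n-1}$, $h^{(n)}\in H^\sigma$ and $\D\phi^{(n)}\in Y^\sigma$, then $\|N(\phi,h)^{(n)}\|_{\sigma,\lambda}\le C\lambda^{1/2}$.
\end{lem}
\begin{proof}
In each case, the term $\tau^2\phi=\tau\cdot\tau\phi$ gains a full power of $\lambda$, so we consider the two other terms.

(i) The null form is bounded by Lemma \ref{prod} (iii). By the same lemma, the norm $|f|_\lambda=\|f\|_{L^\infty(S_\lambda)}+\lambda^\mu\|f\|_{\sigma,\lambda}$ satisfies $|fg|_\lambda\le C|f|_\lambda|g|_\lambda$. From \eqref{Lam} and Lemma \ref{prod} (i) applied to $\re\phi$, we have $|r|_\lambda\le C\lambda^\mu$. Summing the exponential series, we get $|e^r-1-r|_\lambda\le C\lambda^{2\mu}$, which is the desired bound.

(ii) By \eqref{sob}, $[\D\phi^{(m)}]_\lambda\le C\lambda^{1/2}\|\phi\|_{\mathcal X_n}$. The null form is then handled by bilinearity, the Leibniz rule and Lemma \ref{prod} (iii). For the last term, we use the norm
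$$|f|_\lambda=\sum_{m\le n}\Big(\|f^{(m)}\|_{L^\infty(S_\lambda)}+\lambda^{1/2}\|f^{(m)}\|_{1+\alpha,\lambda}\Big),$$
which again satisfies $|fg|_\lambda\le C|f|_\lambda|g|_\lambda$. We have $|r|_\lambda+|\tilde r|_\lambda\le C\lambda^{1/2}$ and $|r-\tilde r|_\lambda\le C\lambda^{1/2}\|\phi-\tilde\phi\|_{\mathcal X_n}$. Since the series of $e^r-1-r$ starts at order two, both bounds follow.

(iii) The terms of $N^{(n)}$ which contain a derivative of order $n$ are, apart from $\tau^2\phi^{(n)}$, multiples of
\begin{equation}\label{top}
\tau^2Q(\phi,\phi^{(n)})\qquad\mbox{and}\qquad(e^r-1)r^{(n)}.
\end{equation}
The others are multiples of $\tau^2Q(\phi^{(m)},\phi^{(n-m)})$ with $0<m<n$, or of $e^r$ times at least two factors $r^{(m)}$ with $m<n$. As in (ii), they are $O(\lambda^{1/2})$ in $\|\cdot\|_{1+\alpha,\lambda}$, hence in $\|\cdot\|_{\sigma,\lambda}$.

As for \eqref{top}, we have $[D\phi]_\lambda+\|e^r-1\|_{L^\infty(S_\lambda)}\le C\lambda^{1/2}$, while $D\phi$ and $e^r-1$ belong to $Y^{1+\alpha}$. If $\sigma\le1$, then $\|\cdot\|_{\sigma,\lambda}=\lambda^{-\sigma}\|\cdot\|_{0,\lambda}$, and we conclude with Lemma \ref{prod} (ii). If $\sigma>1$, then \eqref{sob} gives $[D\phi^{(n)}]_\lambda+\|r^{(n)}\|_{L^\infty(S_\lambda)}\le C\lambda^{1/2}$, and we conclude with Lemma \ref{prod} (iii).
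\end{proof}

\subsection{Regularity of the curve and of the phase}\label{secreg}
\begin{proof}[Proof of Theorem \ref{threg} (i)]
Let $\phi$, $h$ and $\vartheta$ be as in Lemma \ref{first}. We show by induction on $n$ that, for small cut-offs,
\begin{equation}\label{goal}
\chi\phi\in\mathcal X_n,\qquad\chi_0h\in H^{n+1+\alpha},\qquad\chi_0\vartheta\in H^{n+1+\alpha}.
\end{equation}
In view of \eqref{equiv}, this is enough.

\medskip\noindent{\bf Part 1: The case $n=0$.} Consider the property
$$(P_\sigma)\qquad\D(\chi\phi)\in Y^\sigma\mbox{ and }\chi_0h\in H^\sigma\mbox{ for all small cut-offs}.$$
Lemma \ref{first} gives $(P_0)$, because $\chi\phi$ has bounded support. Assume $(P_\sigma)$ for some $\sigma<1+\alpha$, and fix a small cut-off $\chi$. By Lemmas \ref{first} and \ref{nonlin} (i), Proposition \ref{smooth} applies with
$$\psi=\chi\phi,\qquad g=\chi_0h,\qquad F=N(\psi,g),\qquad\eta=\mu,\qquad\sigma'=\min(\sigma+\tfrac\mu2,1+\alpha).$$
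As $\psi=\phi$ near the origin and $g=h$ near $0$, we obtain $(P_{\sigma'})$. After finitely many steps, we reach $(P_{1+\alpha})$. Since $\chi\phi(\cdot,\tau)\to i\chi_0\vartheta$ uniformly, the last step also gives $\chi_0\vartheta\in H^{1+\alpha}$.

\medskip\noindent{\bf Part 2: A rough bound on $\phi^{(n)}$.} Let $n\ge1$, and assume \eqref{goal} at rank $n-1$. Fix a small cut-off $\tilde\chi$ and set $\tilde\phi=\tilde\chi\phi$. We claim that
\begin{equation}\label{rough}
\bar D(\chi\phi^{(n)})\in Y^0\quad\mbox{for all small cut-offs }\chi.
\end{equation}
By Lemma \ref{prod} (ii), the functions $f$ with $\sup_\lambda[\bar Df]_\lambda<\infty$ form a Banach algebra $\mathcal A$ with unit, which acts by multiplication on $\{g:\bar Dg\in Y^0\}$. By \eqref{sob} and \eqref{trace}, $\mathcal A$ contains $\tilde\phi^{(m)}$ for $m<n$. Hence, it contains $e^{-\tilde\phi}$.

Since $\tau\partial_X\tilde\phi^{(n-1)}\in Y^1$, we have $\tilde\phi^{(n)}\in Y^0$. Besides, $h^{(n)}$ is $L^2$ near $0$, and the $X$-derivatives of $\phi$ and $h$ of order less than $n$ are bounded. Therefore, $(e^\phi)^{(n)}$ and $(e^{r+\phi})^{(n)}$ agree near the origin with elements of $Y^0$.

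Now $\Phi$ is of class $H^{n+1+\alpha}$, so the assumption on $u$ gives $U\in H^{n+1}_{loc}$ near the origin. By \eqref{eqU}, the function $V=U^{(n)}\in H^1_{loc}$ satisfies
$$\partial_\mp\partial_\pm V=\kappa_0^p\,\tau^{-\alpha-2}(e^{r+\phi})^{(n)}.$$
Choose a small $\tau_1$ such that $\nabla V(\cdot,\tau_1)\in L^2(-2\tau_1,2\tau_1)$. Integrating along characteristics from $\tau_1$, we get
$$\|\nabla V(\cdot,\tau)\|_{L^2(-\tau_1,\tau_1)}\le C\tau^{-\alpha-1}\quad\mbox{for }0<\tau<\tau_1 .$$
Since $(e^\phi)^{(n)}=\kappa_0^{-1}\tau^\alpha V$, these bounds show that $\bar D\big(\chi(e^\phi)^{(n)}\big)\in Y^0$ for small $\chi$. Finally,
$$\chi\phi^{(n)}=e^{-\tilde\phi}\,\chi\,(e^\phi)^{(n)}-\Pi\big(\tilde\phi^{(1)},\dots,\tilde\phi^{(n-1)}\big)\chi$$
for some polynomial $\Pi$, and \eqref{rough} follows from the action of $\mathcal A$.

\medskip\noindent{\bf Part 3: End of the induction.} Consider the property
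$$(P^n_\sigma)\qquad\D(\chi\phi)^{(n)}\in Y^\sigma\mbox{ and }(\chi_0h)^{(n)}\in H^\sigma\mbox{ for all small cut-offs},$$
for $0\le\sigma\le1+\alpha$. By the Leibniz rule and the induction hypothesis, it is equivalent to the same property for $\chi\phi^{(n)}$ and $\chi_0h^{(n)}$. Thus, Part 2 gives $(P_0^n)$. Differentiate \eqref{eqphi} $n$ times in $X$. If $(P^n_\sigma)$ holds with $\sigma<1+\alpha$, Lemma \ref{nonlin} (iii) allows us to apply Proposition \ref{smooth} with
$$\psi=(\chi\phi)^{(n)},\quad g=(\chi_0h)^{(n)},\quad F=N(\chi\phi,\chi_0h)^{(n)},\quad\eta=\tfrac12,\quad\sigma'=\min(\sigma+\tfrac14,1+\alpha).$$
This gives $(P^n_{\sigma'})$, and we reach $(P^n_{1+\alpha})$ in finitely many steps. Integrating by parts, we see that $\widehat{\chi\phi^{(n)}}(\xi,\tau)\to i\widehat{\chi_0\vartheta^{(n)}}(\xi)$ for all $\xi$ as $\tau\to0$. So the last step also gives $\chi_0\vartheta^{(n)}\in H^{1+\alpha}$. This proves \eqref{goal}.
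\end{proof}

\subsection{Solutions with prescribed curve and phase}\label{seccons}
\begin{proof}[Proof of Theorem \ref{threg} (ii)]
Define $h$ and $\vartheta$ from $T_*$ and $\theta_*$ as in Section 2.1. By \eqref{equiv}, after a modification away from $0$, we may assume that $h,\vartheta\in H^{n+1+\alpha}(\R)$. We modify $T_*$ accordingly away from $x_0$. Then $|T_*'|\le\delta_1<1$ on $\R$, and $\Phi$ is a bi-Lipschitz diffeomorphism from $\{\tau>0\}$ onto $\{t<T_*(x)\}$.

\medskip\noindent{\bf Step 1: Solution of \eqref{eqphi}.} By \eqref{Lam} and Proposition \ref{inv}, the function $\phi_0=i\mathcal P\vartheta+\alpha(\alpha+1)\mathcal S\Lambda h$ belongs to $\mathcal X_n$. For $\tau_0\in(0,1)$, consider the map
$$\phi\mapsto\phi_0+\mathcal S\big({\bf 1}_{\{\tau<\tau_0\}}N(\phi,h)\big)$$
on the closed ball of $\mathcal X_n$ with center $\phi_0$ and radius $1$. The truncated source vanishes on $S_\lambda$ when $\lambda\ge2\tau_0$. Therefore, it satisfies the bounds of Lemma \ref{nonlin} (ii) with $\lambda^{1/2}$ replaced by $(2\tau_0\lambda)^{1/4}$. By \eqref{crit1} and Proposition \ref{inv}, the map is a contraction of the ball when $\tau_0$ is small.

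Its fixed point $\phi$ solves \eqref{eqphi} for $\tau<\tau_0$, and it is real if $\vartheta=0$. By \eqref{trace}, $\phi$ is continuous up to $\tau=0$, and $\phi(\cdot,0)=i\vartheta$ by Proposition \ref{inv}. Using \eqref{crit1} with $\eta=\frac12$, we also record for later use that
\begin{equation}\label{better}
\D(\phi-\phi_0)\in Y^{\alpha+5/4}.
\end{equation}

\noindent{\bf Step 2: Back to the Cauchy problem.} The function $U=\kappa_0\tau^{-\alpha}e^\phi$ is continuous, does not vanish, and solves \eqref{eqU} for $0<\tau<\tau_0$. For a.e.\ $\tau$, its Cauchy data are in $H^{n+1}_{loc}\times H^n_{loc}$. Since $\Lambda h$ is $C^n$ and the nonlinearity is smooth away from $0$, persistence of regularity gives $U\in H^{n+1}_{loc}$. Hence, $u_*=U\circ\Phi^{-1}$ is an $H^{n+1}_{loc}$ solution of the wave equation in \eqref{wave} on a strip $\{T_*(x)-c<t<T_*(x)\}$. For $x$ near $x_0$, we have
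\begin{equation}\label{blow}
|u_*(x,t)|\to\infty\quad\mbox{and}\quad\frac{u_*(x,t)}{|u_*(x,t)|}\to e^{i\theta_*(x)}\qquad\mbox{as }t\to T_*(x).
\end{equation}
Fix $\delta_2\in(\delta_1,1)$. For $t_0<T_*(x_0)$, let $R=(T_*(x_0)-t_0)/\delta_2$ and
$$\Omega=\{t_0\le t<T_*(x),\ |x-x_0|\le R-(t-t_0)\}.$$
The base of $\Omega$ is the whole segment $[x_0-R,x_0+R]\times\{t_0\}$, and $\Omega$ contains the backward light cone of each of its points down to time $t_0$. We choose $t_0$ close enough to $T_*(x_0)$ for $\Omega$ to lie in the strip, and such that $(u_*,\partial_tu_*)$ is in $H^{n+1}\times H^n$ on the base.

Extend these Cauchy data to compactly supported data in $H^{n+1}\times H^n(\R)$, and let $u$ be the corresponding solution of \eqref{wave}. By uniqueness in light cones, $u(x,t-t_0)=u_*(x,t)$ on $\Omega$. Since $R>T_*(x_0)-t_0$, it follows from \eqref{blow} that $T=T_*-t_0$ near $x_0$. As $T$ is $1$-Lipschitz on $\R$ and $\delta_1$-Lipschitz near $x_0$, the points near $x_0$ are non-characteristic. Finally, $\theta=\theta_*$ modulo $2\pi$ by \eqref{blow}.
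\end{proof}

\section{Sharp convergence to the blow-up profile}
We prove here the three items of Theorem \ref{thprof}. We write $\omega=\omega_{1+\alpha}$, and recall that $\omega(e^{-s})\simeq\gamma_p(s)$. In Sections 5.1 and 5.2, we fix $x_0\in\mathcal R$ and replace $\phi$, $h$, $\vartheta$ by their products with a small cut-off, which changes nothing near the origin. By \eqref{goal}, \eqref{sob} and \eqref{trace},
\begin{equation}\label{final}
[\D\phi]_\lambda\le C\omega(\lambda),\qquad|\phi(X,\tau)-i\vartheta(X_1)|\le C\omega(\tau)\quad\mbox{for }|X-X_1|\le\tau,
\end{equation}
and the right-hand side of \eqref{ellest} is at most $C\omega(\tau)$.

\subsection{The rate of convergence}
\begin{proof}[Proof of Theorem \ref{thprof} (i)]
Take $x_1=\mathsf x(X_1)$ near $x_0$ and $s$ large. The segment $(-1,1)\times\{s\}$ corresponds to an arc on which $\tau\simeq e^{-s}$. This arc is covered by a bounded number of strips $S_\lambda$ with $\lambda\simeq e^{-s}$. By \eqref{ys}, $X+\tau$ and $X-\tau$ are functions of $y$ along the arc, with derivatives $\simeq e^{-s}$. Therefore, Lemma \ref{prod} (i) and \eqref{final} give, for a.e.\ $s$,
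$$\int_{-1}^1|\nabla_{y,s}\phi|^2dy\le C\int_{-1}^1\big(|\tau\partial_+\phi|^2+|\tau\partial_-\phi|^2\big)dy\le C\omega(e^{-s})^2.$$
Let $Z=(\ell/\tau)^\alpha e^{\phi-i\vartheta(X_1)}$. Using also \eqref{final} and \eqref{ellest}, we obtain
$$\|Z-1\|_{L^\infty(-1,1)}+\|\nabla_{y,s}Z\|_{L^2(-1,1)}\le C\omega(e^{-s}).$$
By \eqref{dict}, $w_{x_1}=e^{i\theta(x_1)}\kappa(T'(x_1),\cdot)Z$, and $\kappa(T'(x_1),\cdot)$ is bounded in $C^1([-1,1])$. The result follows for a.e.\ large $s$, uniformly in $x_1$, and then for all large $s$ by continuity.
\end{proof}

\subsection{The next term of the profile}
\begin{proof}[Proof of Theorem \ref{thprof} (ii)]
Here $\alpha>\frac12$. Thus, $\omega(\lambda)\simeq\lambda$, and $h$ and $\vartheta$ are $C^1$.

\medskip\noindent{\bf Step 1: Limit of the rescaled functions.} Let $\phi_\lambda(X,\tau)=\lambda^{-1}(\phi(\lambda X,\lambda\tau)-i\vartheta(0))$. We claim that, as $\lambda\to0$,
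\begin{equation}\label{limit}
\phi_\lambda\to\frac{\alpha(\alpha+1)}{2\alpha+1}h'(0)\,\tau+i\vartheta'(0)X\quad\mbox{locally uniformly on }\R\times(0,\infty).
\end{equation}
By \eqref{final} and Lemma \ref{prod} (i), the family is locally bounded and equicontinuous. Any limit point has the form $i\vartheta'(0)X+\psi$, with $|\psi(X,\tau)|\le C\tau$ on $\R\times(0,\infty)$.

Applying \eqref{split} to $F=\tau\partial_X\phi\in Y^{1+\alpha}$, we get
$$[F^\sharp]_\lambda+[\lambda\partial_XF^\flat]_\lambda\le C\lambda^{\alpha+1/2}+C\lambda^2\Big(\int_{|\xi|\le2/\lambda}k^{2-2\alpha}d\xi\Big)^{1/2}=o(\lambda).$$
Using this on $S_{c\lambda}$ for each fixed $c>0$, we see that $\partial_X^2\phi_\lambda\to0$ in the sense of distributions. So $\psi$ is affine in $X$. Being bounded in $X$, it depends only on $\tau$.

Next, $[N(\phi,h)]_\lambda\le C\lambda^2$ by \eqref{final} and Lemma \ref{prod}, while $\lambda^{-1}\Lambda h(\lambda X,\lambda\tau)\to-2h'(0)\tau$. Passing to the limit in \eqref{eqphi}, we find
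$$\tau^2\psi''-2\alpha\tau\psi'-2(\alpha+1)\re\psi=-2\alpha(\alpha+1)h'(0)\tau .$$
Hence, $\psi-\frac{\alpha(\alpha+1)}{2\alpha+1}h'(0)\tau$ is a real linear combination of $\tau^{-1}$, $\tau^{2\alpha+2}$, $i$ and $i\tau^{2\alpha+1}$. It is bounded by $C\tau$ on $(0,\infty)$, so it vanishes. This proves \eqref{limit}.

\medskip\noindent{\bf Step 2: Back to self-similar variables.} Take $X_1=0$. From \eqref{ell} and \eqref{ys}, we have, uniformly for $|y|<1$,
$$\frac\ell\tau=1-h'(0)\frac{X^2+\tau^2}{2\tau}+o(\tau),\qquad e^s(X,\tau)\to\frac{(y+\delta,\ 1+\delta y)}{\sqrt{1-\delta^2}}.$$
With \eqref{dict} and \eqref{limit}, this gives
$$\frac{w_{x_0}(y,s)}{e^{i\theta(x_0)}\kappa(\delta,y)}=1+\frac{\alpha h'(0)}2\Big(\frac\tau{2\alpha+1}-\frac{X^2}\tau\Big)+i\vartheta'(0)X+o(e^{-s}).$$
It remains to substitute $h'(0)=T''(x_0)(1-\delta^2)^{-3/2}$ and $\vartheta'(0)=\theta'(x_0)(1-\delta^2)^{-1/2}$.
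\end{proof}

\subsection{Optimality of the rate}
\begin{proof}[Proof of Theorem \ref{thprof} (iii)]
If $p<5$, we apply Theorem \ref{threg} (ii) at $x_0=0$, with $T_*$ constant and $\theta_*(x)=x$. By item (ii), $e^s(w_0-\kappa_0)\to i\kappa_0y$ uniformly. Hence, $\|q_0(s)\|_{\mathcal H}\ge ce^{-s}$ for large $s$, and we are done.

Assume now that $p\ge5$. Then $\omega_{\alpha+5/4}(\tau)=o(\omega(\tau))$ as $\tau\to0$. Since increasing $\varepsilon$ only strengthens the statement, we may assume that
\begin{equation}\label{eps}
\omega_{\alpha+5/4}(e^{-s})\le\varepsilon(s)\,\omega(e^{-s}).
\end{equation}
Write $\Delta_\tau f=f(\frac\tau2,\tau)-f(-\frac\tau2,\tau)$. The map $\vartheta\mapsto\Delta_\tau\mathcal P\vartheta$ is a continuous linear form on the real space $H^{1+\alpha}(\R)$, with symbol $2i\sin(\frac{\tau\xi}2)B_0(\tau k)$. Since $B_0(0)=1$, the square of its norm is, for small $\tau$, at least
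$$c\,\tau^2\int_{|\xi|\le c/\tau}\xi^2k^{-2-2\alpha}d\xi\ge c'\omega(\tau)^2.$$
By the Banach--Steinhaus theorem, there is a real $\vartheta\in H^{1+\alpha}(\R)$ such that
\begin{equation}\label{BS}
\limsup_{s\to\infty}\frac{|\Delta_{e^{-s}}\mathcal P\vartheta|}{\varepsilon(s)\,\omega(e^{-s})}=+\infty .
\end{equation}
Consider the solution built in Section \ref{seccons} from this $\vartheta$, with $h=0$, $n=0$ and $x_0=0$. In this case, $\phi_0=i\mathcal P\vartheta$, $\tau=e^{-s}$ and $w_0(y,s)=\kappa_0e^{\phi(y\tau,\tau)}$, and the profile does not depend on $y$. Since $\phi$ is continuous at the origin, we have for large $s$
$$|\Delta_\tau\phi|\le C\big|w_0(\tfrac12,s)-w_0(-\tfrac12,s)\big|\le C\|q_0(s)\|_{\mathcal H}.$$
On the other hand, \eqref{better}, \eqref{trace} and \eqref{eps} give $|\Delta_\tau(\phi-i\mathcal P\vartheta)|\le C\varepsilon(s)\omega(e^{-s})$. The conclusion follows from \eqref{BS}.
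\end{proof}

\appendix
\section{Pointwise and product estimates}\label{app}
We prove Lemma \ref{prod} here. For $X_1\in\R$, let $K=S_\lambda\cap\{|X-X_1|<\lambda\}$ and $K^*=S_\lambda\cap\{|X-X_1|<3\lambda\}$. Set $\langle F\rangle=\lambda^{-1}\|F\|_{L^2(K)}$ and $\langle F\rangle^*=\lambda^{-1}\|F\|_{L^2(K^*)}$. As functions of $X_1$, both have supremum $\simeq[F]_\lambda$ and $L^2$ norm $\simeq\|F\|_{0,\lambda}$.

\medskip\noindent(i) The derivative of $\partial_\pm f$ along the line $\tau\mapsto(a\mp\tau,\tau)$ is $\Box f$. By the one-dimensional Sobolev inequality on this line, we have $|\tau\partial_\pm f|\le f_\pm(X\pm\tau)$ a.e., where
$$f_\pm(a)=C\Big(\frac1\lambda\int_{\lambda/2}^\lambda|Df(a\mp\tau,\tau)|^2d\tau\Big)^{1/2}.$$
Fubini's theorem gives
\begin{equation}\label{flux}
\int_{|a-X_1|<2\lambda}f_\pm(a)^2\,da\le C\lambda\big(\langle Df\rangle^*\big)^2,
\end{equation}
which proves the first claim. Let $J_\pm$ be the interval described by $X\pm\tau$ along the segment $[P,P']$. Integrating along this segment, after a regularization, we get
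$$|f(P)-f(P')|\le\frac C\lambda\Big(\int_{J_+}f_++\int_{J_-}f_-\Big).$$
With the Cauchy--Schwarz inequality and \eqref{flux}, this gives the H\"older estimate. It also bounds the oscillation of $f$ on $K$ by $C\langle Df\rangle^*$, so that
\begin{equation}\label{supK}
\|f\|_{L^\infty(K)}\le C\langle\bar Df\rangle^* .
\end{equation}

\noindent(ii) Taking $X+\tau$ and $X-\tau$ as variables of integration, we deduce from \eqref{flux} that
\begin{equation}\label{null}
\langle\tau^2\partial_+f\,\partial_-g\rangle\le C\langle Df\rangle^*\langle Dg\rangle^* .
\end{equation}
Since $\Box(fg)=f\Box g+g\Box f+2Q(f,g)$, estimates \eqref{supK} and \eqref{null} yield $\langle\bar D(fg)\rangle\le C\langle\bar Df\rangle^*\langle\bar Dg\rangle^*$. It remains to take the supremum or the $L^2$ norm in $X_1$.

\medskip\noindent(iii) We write $FG=F^\flat G^\flat+F^\flat G^\sharp+F^\sharp G$. To the first term, we apply the first bound of \eqref{min} and the classical inequality
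$$\|ab\|_{H^m}\le C\big(\|a\|_{L^\infty}\|b\|_{H^m}+\|b\|_{L^\infty}\|a\|_{H^m}\big),\qquad m\ge0$$
(see \cite{BCD}). To the other two, we apply the second bound of \eqref{min}. With \eqref{split}, this gives
$$\|FG\|_{\sigma,\lambda}\le C\big(\|F^\flat\|_\infty\|G\|_{\sigma,\lambda}+\|G^\flat\|_\infty\|F\|_{\sigma,\lambda}\big)+\lambda^{-\sigma}\|F^\sharp G\|_{0,\lambda}.$$
Note that $F^\flat$ is the convolution of $F$ with a Schwartz kernel at scale $\lambda$. For $F=f$ and $G=g$, the first estimate then follows from \eqref{split}.

For the second, take $F=\tau\partial_+f$ and $G=\tau\partial_-g$. By (i), $\|F^\flat\|_\infty\le C[Df]_\lambda$ and $\|G^\flat\|_\infty\le C[Dg]_\lambda$. Moreover, $F^\sharp=\tau\partial_+(f^\sharp)$ and $D(f^\sharp)=(Df)^\sharp$. Thus, \eqref{null} and \eqref{split} give
$$\|F^\sharp G\|_{0,\lambda}\le C[Dg]_\lambda\|(Df)^\sharp\|_{0,\lambda}\le C\lambda^\sigma[Dg]_\lambda\|Df\|_{\sigma,\lambda}.$$
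Exchanging $f$ and $g$, we bound the other half of $Q(f,g)$ in the same way. \qed

\begin{thebibliography}{99}
\bibitem{A1} A. Azaiez, Blow-up profile for the complex-valued semilinear wave equation, {\it Trans. Amer. Math. Soc.} 367 (2015); arXiv:1306.4837.
\bibitem{A2} A. Azaiez, Refined regularity for the blow-up set at non characteristic points for the complex semilinear wave equation, arXiv:1606.02863.
\bibitem{AJZ} A. Azaiez, J. Jendrej and H. Zaag, Scalar behavior for a complex multi-soliton arising in blow-up for a semilinear wave equation, {\it Proc. Lond. Math. Soc.} 132 (2026), e70128.
\bibitem{AZ} A. Azaiez and H. Zaag, A modulation technique for the blow-up profile of the vector-valued semilinear wave equation, {\it Bull. Sci. Math.} 141 (2017).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
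\bibitem{CF} L. A. Caffarelli and A. Friedman, Differentiability of the blow-up curve for one-dimensional nonlinear wave equations, {\it Arch. Rational Mech. Anal.} 91 (1985).
\bibitem{CMZ} T. Cazenave, Y. Martel and L. Zhao, Solutions with prescribed local blow-up surface for the nonlinear wave equation, arXiv:1904.03893.
\bibitem{IKT} H. Inci, T. Kappeler and P. Topalov, On the regularity of the composition of diffeomorphisms, {\it Mem. Amer. Math. Soc.} 226 (2013).
\bibitem{KL} I. Kadar and W. Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.
\bibitem{KT} M. Keel and T. Tao, Local and global well-posedness of wave maps on $\R^{1+1}$ for rough data, {\it Int. Math. Res. Not.} (1998).
\bibitem{Ki} S. Kichenassamy, {\it Fuchsian Reduction}, Birkh\"auser, 2007.
\bibitem{KiL} S. Kichenassamy and W. Littman, Blow-up surfaces for nonlinear wave equations, I and II, {\it Comm. Partial Differential Equations} 18 (1993).
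\bibitem{KV} R. Killip and M. Visan, Smooth solutions to the nonlinear wave equation can blow up on Cantor sets, arXiv:1103.5257.
\bibitem{Li} W. Li, Scattering towards the singularity for the wave equation and the linearized Einstein--scalar field system in Kasner spacetimes, preprint, 2024.
\bibitem{MZ1} F. Merle and H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, {\it J. Funct. Anal.} 253 (2007).
\bibitem{MZ2} F. Merle and H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, {\it Comm. Math. Phys.} 282 (2008).
\bibitem{N} N. Nouaili, $C^{1,\alpha}$ regularity of the blow-up curve at non characteristic points for the one dimensional semilinear wave equation, {\it Comm. Partial Differential Equations} 33 (2008).
\bibitem{W} G. N. Watson, {\it A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.
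\bibitem{Z} H. Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245.
\end{thebibliography}
\end{document}
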